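\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\1}{\boldsymbol{1}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\dto}{\rightsquigarrow}
\newcommand{\rmd}{\mathrm{d}}

\begin{document}

\begin{center}
{\bf STATIONARITY AND REGULAR VARIATION OF\\
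INTEGRATED ARCH($\infty$) PROCESSES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
Whether the FIGARCH equations with positive intercept have a strictly stationary solution has been an open problem since the model was proposed in 1996. We give a necessary and sufficient condition, which extends to general integrated ARCH($\infty$) equations. The backward tail chain can be constructed before the process is known to exist, and a solution exists precisely if the growth rate $\gamma$ attached to this chain is positive. For memory parameter $d \geq 1/2$ this is so for all non-degenerate innovations. The FIGARCH$(0,d,0)$ process exists if and only if $d$ exceeds a threshold $d_c$, and $0.34 < d_c < 1/2$ for Gaussian innovations. Under mild conditions on the innovations, the volatility is jointly regularly varying and $\Pr(|X_0| > x) \sim \omega/(\gamma x^2)$, where $\omega$ is the intercept.
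\end{quote}

% =====================================================================
\section{Introduction}
\label{S:intro}

Let $\{\eps_t : t \in \ZZ\}$ be independent and identically distributed with $\E[\eps_0^2] = 1$. The ARCH($\infty$) equations driven by these innovations are
\begin{equation}
\label{E:ARCH}
  X_t = \sigma_t \eps_t, \qquad
  \sigma_t^2 = \omega + \sum_{j \geq 1} a_j X_{t-j}^2, \qquad t \in \ZZ,
\end{equation}
with $\omega \geq 0$ and $a_j \geq 0$. Throughout, the equations are {\em integrated}, that is, $\sum_j a_j = 1$. The leading case is the FIGARCH$(p,d,q)$ model of Baillie, Bollerslev and Mikkelsen \cite{BBM96}, in which
\begin{equation}
\label{E:FIGARCH}
  1 - \sum_{j \geq 1} a_j w^j = (1-w)^d \, \frac{\phi(w)}{\beta(w)}, \qquad 0 < d < 1.
\end{equation}
Here $\phi$ and $\beta$ are real polynomials without zeros in the closed unit disc, with $\phi(0) = \beta(0) = 1$, and such that all $a_j$ are nonnegative. A {\em stationary solution} is a strictly stationary process $\{(X_t, \sigma_t)\}$ with $0 \leq \sigma_t < \infty$ that satisfies \eqref{E:ARCH}. It is {\em causal} if $\sigma_t$ is a function of $\eps_{t-1}, \eps_{t-2}, \ldots$ Our goal is to decide when there is a stationary solution with $\omega > 0$, and to describe its extremes.

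For integrated GARCH equations of finite order, both matters are understood. Existence is due to Nelson \cite{Nelson90} and Bougerol and Picard \cite{BP92}, and regular variation follows from the theory of Kesten \cite{Kesten73} and Goldie \cite{Goldie91}; see \cite{BDM02}. Kazakevi\v{c}ius and Leipus \cite{KL03} proved existence for exponentially decaying coefficients. Stationarity of FIGARCH for every $d$ was asserted in \cite{BBM96}, but without a valid proof; see the discussion in \cite{KL03, DRS08, GSS18}. The best result known to us is that of Douc, Roueff and Soulier \cite{DRS08}: a solution exists if $\sum_j a_j^\theta < \infty$ for some $\theta < 1$ and
\begin{equation}
\label{E:DRS}
  \sum_{j \geq 1} a_j \log a_j + \E[\eps_0^2 \log \eps_0^2] > 0.
\end{equation}
This covers FIGARCH$(0,d,0)$ for $d$ close enough to one. For the different problem with $\omega = 0$, raised by Ding and Granger \cite{DG96}, Giraitis, Surgailis and \v{S}karnulis \cite{GSS18} determined when there is a non-zero solution with finite fourth moment.

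Our main tool, a size-biased law, parallels the adjoint relation of Segers \cite{Segers07}, extended in \cite{BS09}. Suppose that a stationary nonnegative Markov chain is regularly varying with index $\alpha$, and that at high levels each step multiplies it by a copy of $A$. Then a step backwards from a high level multiplies it by a copy of $A^*$, where
\begin{equation}
\label{E:Segers}
  \E[f(A^*)] = \E[f(1/A) A^\alpha] + (1 - \E[A^\alpha]) f(0).
\end{equation}
In \cite{Segers07}, stationarity and regular variation are the hypotheses and the backward chain is the conclusion. We argue in the opposite direction. The equality $\sum_j a_j = 1$ suggests $\alpha = 1$ for $\sigma_t^2$, and the corresponding tilt of the past innovations makes sense whether or not \eqref{E:ARCH} can be solved. Stationarity and regular variation are then derived from the tilted law.

There are two main results. First, a stationary solution with $\omega > 0$ exists if and only if a growth rate $\gamma$, computed under the tilted law, is positive (Theorem~\ref{T:exist}). For FIGARCH this always holds if $d \geq 1/2$. For FIGARCH$(0,d,0)$ it holds exactly above a threshold $d_c < 1/2$, which is positive as soon as $\eps_0$ has a moment of order greater than two (Theorem~\ref{T:threshold}). The assertion in \cite{BBM96} is thus false for small $d$. Second, the number $\gamma$ also gives the exact tail of the solution (Theorem~\ref{T:tail}), and the tilted law gives its back-and-forth tail chain (Theorem~\ref{T:BFTC}). We do not obtain a closed formula for $d_c$.

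The terms of the Volterra series of \eqref{E:ARCH} are the partition functions of a disordered pinning model at its annealed critical point. We have not seen this noted, and it brings in further related work. For regularly varying $a_j$ and under moment assumptions, the quenched and annealed critical points differ at every disorder strength if and only if the renewal sequence is not square summable \cite{DGLT09, GLT10, BL18}. Together with Mourrat's summability theorem \cite{Mourrat12}, this would yield the existence part of Corollary~\ref{C:square} under those extra assumptions. An entropy criterion akin to $\gamma > 0$ for the two critical points to differ is due to Cheliotis and den Hollander \cite{CdH13}, and the martingale $W_n$ below is that of Lacoin \cite{Lacoin10}. These results do not characterize convergence of the series when the two critical points coincide, nor do they describe its tail. The plan of Propositions~\ref{P:zero} and \ref{P:dom} is adapted from the proof by Junk and Lacoin \cite{JL24, JL25} that strong and very strong disorder agree for directed polymers. For polymers, the same authors found the tail of the partition function up to constants \cite{JLtail}.

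Section~\ref{S:adjoint} introduces the tilted law and $\gamma$, and section~\ref{S:moments} relates $\gamma$ to moment bounds. Existence is settled in section~\ref{S:exist}. Marginal and joint regular variation are treated in sections~\ref{S:tail} and \ref{S:BFTC}, and section~\ref{S:examples} contains examples and a counterexample.

As to notation, $x \wedge y = \min(x,y)$, $x_+ = \max(x,0)$, $\E[X; A] = \E[X \1(A)]$, and $\dto$ is weak convergence. We write $f \asymp g$ if $f/g$ is eventually bounded away from zero and infinity. Positive constants $c$ and $C$ may depend on $(a_j)$ and on the law of $\eps_0$, and may change from line to line.

% =====================================================================
\section{The adjoint law}
\label{S:adjoint}

The following condition is in force from here on. Its second part holds for FIGARCH with any $\delta < d$.

\begin{condition}
\label{C:basic}
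We have $\Pr(\eps_0^2 = 1) < 1$, and $m = \sum_j j^\delta a_j < \infty$ for some $0 < \delta \leq 1$.
\end{condition}

It is convenient to count time backwards. Put $\zeta_n = \eps_{-n}^2$, let $\zeta$ be a generic copy, and let $\F_n$ be generated by $\{\eps_{-k} : k \leq n\}$. For integers $i \leq n$ and $k \geq 0$, define
\[
  Z_{i,n}^{(k)} = \sum_{i = n_0 < \cdots < n_k = n} \; \prod_{l=1}^k a_{n_l - n_{l-1}} \zeta_{n_l},
  \qquad Z_{i,n} = \sum_{k \geq 0} Z_{i,n}^{(k)},
  \qquad S_i = \sum_{n \geq i} Z_{i,n},
\]
so that $Z_{i,i} = 1$. Then $S_i = 1 + \sum_j a_j \zeta_{i+j} S_{i+j}$. Iteration of \eqref{E:ARCH} shows that every solution satisfies $\sigma_t^2 \geq \omega S_{-t}$. This gives the known fact \cite{KL02} that, for $\omega > 0$,
\begin{equation}
\label{E:Volterra}
  \mbox{a stationary solution exists if and only if $S_0 < \infty$ almost surely.}
\end{equation}
In that case $\sigma_t^2 = \omega S_{-t}$ defines a causal stationary solution, called the {\em minimal} one.

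Put $\bar a_j = \sum_{i > j} a_i$ and $W_{i,n} = \sum_{k=i}^n Z_{i,k} \bar a_{n-k}$. The first index of $Z$ and $W$ is omitted when it is zero. For $n \geq 1$,
\[
  Z_n = \zeta_n \hat Z_n, \qquad \hat Z_n = \sum_{k=0}^{n-1} a_{n-k} Z_k, \qquad
  \Delta_n := W_n - W_{n-1} = (\zeta_n - 1) \hat Z_n.
\]
Hence $W_n$ is a nonnegative martingale with mean one. The numbers $u_n = \E[Z_n]$ form the renewal sequence of $(a_j)$. Solving the renewal equation $Z_n = \Delta_n + \hat Z_n$ yields
\begin{equation}
\label{E:expansion}
  Z_n = u_n + \sum_{k=1}^{n} u_{n-k} \Delta_k, \qquad
  \hat Z_n = u_n + \sum_{k=1}^{n-1} u_{n-k} \Delta_k.
\end{equation}

\begin{definition}
\label{D:adjoint}
Under the adjoint law $\Pr^*$, the sequence $0 = \tau_0 < \tau_1 < \cdots$ is a renewal process with step distribution $(a_j)$. Given this process, the innovations are independent; $\eps_{-n}$ has law $x^2 \Pr(\eps_0 \in \rmd x)$ if $n \in \{\tau_1, \tau_2, \ldots\}$ and has its original law otherwise.
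\end{definition}

If $a_1 = 1$, then $1/\zeta_n$ has under $\Pr^*$, for $n \geq 1$, the law \eqref{E:Segers} with $A = \zeta$ and $\alpha = 1$. In general the same tilt is applied along a random sequence of lags, as in the spine construction for polymers \cite{Birkner04}. Summing over the renewal epochs, we find for nonnegative $\F_n$-measurable $f$ that
\begin{equation}
\label{E:adjoint}
  \E^*[f] = \E[f W_n], \qquad \E^*[f; \tau_k = n] = \E[f Z_n^{(k)}].
\end{equation}

The epochs $\tau_i$ cut the sequence $\zeta_1, \zeta_2, \ldots$ into blocks, which are independent and identically distributed under $\Pr^*$. For $0 \leq i \leq j$, the variable
\[
  L_{i,j} = \log Z_{\tau_i, \tau_j}^{(j-i)}
\]
is a finite function of blocks $i+1, \ldots, j$, and $L_{i,k} \geq L_{i,j} + L_{j,k}$ for $i \leq j \leq k$. By \eqref{E:adjoint},
\[
  b_k(r) := \E^* \bigl[ e^{(r-1) L_{0,k}} \bigr] = \sum_n \E \bigl[ (Z_n^{(k)})^r \bigr], \qquad r > 0.
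\]
Fix $\theta_0 \in (0,1)$ with $\delta \theta_0 > 2(1 - \theta_0)$. By H\"older's inequality, every nonnegative sequence $z$ satisfies
\begin{equation}
\label{E:Holder}
  \sum_{j \geq 1} z(j)^{\theta_0} \leq C \Bigl( \sum_{j \geq 1} j^{\delta/2} z(j) \Bigr)^{\theta_0}.
\end{equation}

\begin{lemma}
\label{L:gamma}
We have $b_k(\theta_0) \leq Ck$ for $k \geq 1$. The growth rate
\begin{equation}
\label{E:gamma}
  \gamma = \lim_{k \to \infty} \frac{1}{k} \E^*[L_{0,k}]
  = \sup_{k \geq 1} \frac{1}{k} \sum_n \E \bigl[ Z_n^{(k)} \log Z_n^{(k)} \bigr]
\end{equation}
is well defined, and $0 \leq \gamma \leq \E[\zeta \log \zeta] \leq \infty$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $b_k(\theta_0) \leq \sum_n \Pr^*(\tau_k = n)^{\theta_0}$. The first claim follows from \eqref{E:Holder} and $\E^*[\tau_k^\delta] \leq km$. Hence the negative part of $L_{0,k}$ is integrable and $\E^*[L_{0,k}] \geq -C \log(2k)$. Superadditivity and \eqref{E:adjoint} give \eqref{E:gamma} and $\gamma \geq 0$. Finally, $\Sigma = \sum_n Z_n^{(k)}$ is a convex combination of products of $k$ distinct $\zeta$'s. Therefore $\E^*[L_{0,k}] \leq \E[\Sigma \log \Sigma] \leq k \E[\zeta \log \zeta]$.
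\end{proof}

The term $k = 1$ in \eqref{E:gamma} is the left-hand side of \eqref{E:DRS}.

% =====================================================================
\section{Growth rate and moments}
\label{S:moments}

This section contains the estimates behind Theorem~\ref{T:exist}. Put
\[
  \bar Z = \sup_{n \geq 0} Z_n, \qquad
  \kappa = \Var(\zeta) \sum_{j \geq 1} u_j^2 \in (0, \infty].
\]

\begin{proposition}
\label{P:positive}
If $\gamma > 0$, then $b_k(\theta)$ decays exponentially in $k$ for every $\theta < 1$ close enough to one, and $\E[S_0^\theta] < \infty$ for all $0 < \theta < 1$.
\end{proposition}

\begin{proof}
Choose $k$ with $\E^*[L_{0,k}] > 0$. As $\eta \downarrow 0$, the variable $(1 - e^{-\eta L_{0,k}})/\eta$ increases to $L_{0,k}$, and it is integrable for $\eta = 1 - \theta_0$. So $b_k(\theta) < 1$ for all $\theta < 1$ close to one. By superadditivity of $L$ and independence of the blocks, $b_{i+j}(\theta) \leq b_i(\theta) b_j(\theta)$. This gives exponential decay, and $\E[S_0^\theta] \leq \sum_j b_j(\theta) < \infty$.
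\end{proof}

The next proof is a rare-stretch argument, as in \cite{GT06}, carried out under the adjoint law.

\begin{proposition}
\label{P:zero}
If $\gamma = 0$, then there exists $r > 1$ such that $\Pr(\bar Z > v) \leq v^{-r}$ for all $v > 1$.
\end{proposition}

\begin{proof}
By Jensen's inequality and Lemma~\ref{L:gamma},
\[
  \E^* \Bigl[ \max_{0 \leq i \leq k} (-L_{0,i}) \Bigr]
  \leq \frac{1}{1 - \theta_0} \log \sum_{i=0}^k b_i(\theta_0) \leq C \log(2k),
\]
and the same bound holds for $\max_{j \leq k} (-L_{j,k})$. We have $L_{i,j} \leq L_{0,k} - L_{0,i} - L_{j,k}$, and $\E^*[L_{0,k}] \leq 0$ because $\gamma = 0$. So the nonnegative variable $\max_{0 \leq i \leq j \leq k} L_{i,j}$ has mean at most $C_1 \log(2k)$, for some $C_1 \geq 1$. With probability at least $1/2$ it does not exceed $2 C_1 \log(2k)$.

Take $k = lN$. The maximum dominates $N$ independent copies of $L_{0,l}$, whence
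\[
  \Pr^* \bigl( L_{0,l} > 2 C_1 \log(2lN) \bigr) \leq 1 - 2^{-1/N} \leq 1/N, \qquad l, N \geq 1.
\]
For $r = 1 + 1/(4C_1)$ this implies $b_l(r) \leq Cl$, and thus
\[
  \E[Z_n^r] \leq n^{r-1} \sum_{l=1}^n b_l(r) \leq C n^3, \qquad n \geq 1.
\]
Now use $Z_{0,n'} \geq Z_{0,n} Z_{n,n'}$ and restart each time a factor greater than $v$ has been gained. For all $j, l \geq 1$ this gives
\[
  \Pr \Bigl( \max_{n \leq l} Z_n > v \Bigr)^j
  \leq \Pr \Bigl( \max_{n \leq jl} Z_n > v^j \Bigr) \leq C (jl)^4 v^{-jr}.
\]
Take $j$th roots, let $j \to \infty$, and then let $l \to \infty$.
\end{proof}

To pass from $\bar Z$ to the martingale we use a quadratic functional of the kind introduced by Carmona and Hu \cite{CH06} and Yoshida \cite{Yoshida10}.

\begin{proposition}
\label{P:dom}
If $\kappa > 1$, $1 < r < 2$ and $\E[\bar Z^r] < \infty$, then $\sup_n \E[W_n^r] < \infty$.
\end{proposition}

\begin{proof}
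Choose $0 < \lambda < 1 < K$ such that, with $G = \sum_{j \geq 1} \lambda^j u_j^2$,
\[
  \kappa' := G \, \E[(\zeta \wedge K - 1)^2] > 1.
\]
Put $p_{n,j} = \E[Z_{n+j} \mid \F_n]$ and $J_n = \sum_{j \geq 1} \lambda^j p_{n,j}^2$. By induction on $j$, $p_{n,j}$ is a linear combination of $Z_0, \ldots, Z_n$ with deterministic nonnegative coefficients of sum at most one, the coefficient of $Z_n$ being $u_j$. By \eqref{E:expansion}, $p_{n-1,1} = \hat Z_n$ and $p_{n,j} = p_{n-1,j+1} + u_j \Delta_n$. Consequently
\begin{equation}
\label{E:J}
  J_n = \lambda^{-1} J_{n-1} - \hat Z_n^2 + 2 B_n \Delta_n + G \Delta_n^2,
  \qquad B_n = \sum_{j \geq 1} \lambda^j u_j p_{n-1,j+1}.
\end{equation}

Fix $v \geq 1$ and let $T = \inf\{n : Z_n > v\}$. For $n \leq T$, let $J_n'$ and $\Delta_n'$ be the values taken by $J_n$ and $\Delta_n = Z_n - \hat Z_n$ when $Z_n$ is replaced by $Z_n \wedge Kv$. Nothing changes for $n < T$, and \eqref{E:J} holds for the primed variables. On $\{n \leq T\}$ we have $\hat Z_n \leq v$, $0 \leq B_n \leq Cv$ and $J_n' \leq C (\bar Z \wedge v)^2$, as well as
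\[
  G \, \E[(\Delta_n')^2 \mid \F_{n-1}] \geq \kappa' \hat Z_n^2, \qquad
  \E[\Delta_n' \mid \F_{n-1}] = - \E[(Z_n - Kv)_+ \mid \F_{n-1}].
\]
Use $\lambda^{-1} J'_{n-1} \geq J'_{n-1}$, sum \eqref{E:J} over $n \leq T \wedge l$, take expectations, and let $l \to \infty$. The result is
\[
  G \Bigl( 1 - \frac{1}{\kappa'} \Bigr) \E \Bigl[ \sum_{n \leq T} (\Delta_n')^2 \Bigr]
  \leq C \E[(\bar Z \wedge v)^2] + C v \E[Z_T; T < \infty]
  \leq C \E[\bar Z (\bar Z \wedge v)].
\]
It follows that
\[
  \Pr \Bigl( \sum_n \Delta_n^2 > v^2 \Bigr)
  \leq \Pr(\bar Z > v) + C v^{-2} \E[\bar Z (\bar Z \wedge v)].
\]
Multiply by $v^{r-1}$ and integrate over $v \geq 1$. Since $\int_0^\infty v^{r-3} z (z \wedge v) \, \rmd v$ is a finite multiple of $z^r$, we obtain $\E[(\sum_n \Delta_n^2)^{r/2}] < \infty$. Burkholder's inequality completes the proof.
\end{proof}

It remains to treat $\kappa \leq 1$. The case $\kappa < 1$ is the standard second moment computation \cite{GSS18, Lacoin10}. For the single value $\kappa = 1$ we need the regularity assumption
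\begin{equation}
\label{E:regular}
  a_j \asymp j^{-1-d} \qquad \mbox{for some $0 < d < 1$},
\end{equation}
which every FIGARCH model satisfies.

\begin{lemma}
\label{L:L2}
If $\kappa < 1$, then $\sup_n \E[W_n^2] < \infty$. If $\kappa = 1$ and \eqref{E:regular} holds, then $\Pr(S_0 = \infty) > 0$.
\end{lemma}

\begin{proof}
By \eqref{E:expansion}, $\E[\Delta_n^2] = \Var(\zeta) \{ u_n^2 + \sum_{k < n} u_{n-k}^2 \E[\Delta_k^2] \}$. For $\kappa < 1$, summation gives $\sum_n \E[\Delta_n^2] \leq \kappa/(1 - \kappa)$.

Let $\kappa = 1$ and assume \eqref{E:regular}. Wald's identity, applied to the steps truncated at $n$, gives $U_n := \sum_{j=0}^{n-1} u_j \asymp n / \E^*[\tau_1 \wedge n] \asymp n^d$. Define $H_n = 1 + \sum_{k=1}^{n-1} a_{n-k} \zeta_k H_k$ and $D_n = (\zeta_n - 1) H_n$ for $n \geq 1$. As in \eqref{E:expansion},
\[
  \sum_{i=1}^n \zeta_i Z_{i,n} = \zeta_n H_n = \sum_{k=1}^n u_{n-k} (1 + D_k), \qquad
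  H_n = U_n + \sum_{k=1}^{n-1} u_{n-k} D_k.
\]
With $\lambda = e^{-1/N}$, put
\[
  \Sigma_N = \sum_{n \geq 1} \lambda^n \zeta_n H_n
  = \Bigl( \sum_{j \geq 0} \lambda^j u_j \Bigr) \sum_{k \geq 1} \lambda^k (1 + D_k).
\]
The first factor is of order $N^d$. By orthogonality of the $D_k$ and because $\kappa = 1$,
\[
  \sum_{k \geq 1} \lambda^{2k} \E[D_k^2]
  = \frac{\sum_{n \geq 1} \lambda^{2n} U_n^2}{\sum_{j \geq 1} (1 - \lambda^{2j}) u_j^2}.
\]
The numerator is at most $C N^{1+2d}$. For a large fixed integer $l$, the denominator is at least $c (U_{lN} - U_N)^2/(lN) \geq c N^{2d-1}$, by the Cauchy--Schwarz inequality. Hence $N^{-1-d} \Sigma_N$ is bounded in $L^2$, while its mean is bounded away from zero.

Suppose that $S_0 < \infty$ almost surely. Then $\sum_i i^{-1-d} \zeta_i S_i < \infty$. As $\Sigma_N \leq \sum_i \lambda^i \zeta_i S_i$ and $N^{-1-d} \lambda^i \leq C i^{-1-d}$, dominated convergence gives $N^{-1-d} \Sigma_N \to 0$ almost surely, a contradiction.
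\end{proof}

% =====================================================================
\section{Stationary solutions}
\label{S:exist}

By \eqref{E:adjoint}, the laws of $\{\eps_t\}$ under $\Pr$ and $\Pr^*$ are mutually singular if and only if $W_n \to 0$ $\Pr$-almost surely. We then write $\Pr^* \perp \Pr$.

\begin{theorem}
\label{T:exist}
Assume Condition~\ref{C:basic} and let $\omega > 0$. If $\kappa = 1$, assume \eqref{E:regular} as well. The following statements are equivalent:
\begin{itemize}
\item[(i)] equations \eqref{E:ARCH} have a stationary solution;
\item[(ii)] $\gamma > 0$;
\item[(iii)] $\kappa > 1$ and $\Pr^* \perp \Pr$;
\item[(iv)] $\kappa > 1$ and $\sup_n \E[W_n^r] = \infty$ for every $r > 1$.
\end{itemize}
In that case the minimal solution satisfies $\E[|X_0|^r] < \infty$ for $0 < r < 2$. Under \eqref{E:regular}, it is the only stationary solution.
\end{theorem}

\begin{proof}
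By \eqref{E:Volterra} and Proposition~\ref{P:positive}, (ii) implies (i) and the moment bound. If (i) holds, then $\sum_k Z_k < \infty$, and $W_n = \sum_{k \leq n} Z_k \bar a_{n-k} \to 0$ by dominated convergence. Lemma~\ref{L:L2} then excludes $\kappa \leq 1$, which proves (iii). Since $\E[W_n] = 1$, (iii) implies (iv). Finally, if $\kappa > 1$ and $\gamma = 0$, then $W_n$ is bounded in $L^r$ for some $r > 1$ by Propositions~\ref{P:zero} and \ref{P:dom}. So (iv) implies (ii).

For uniqueness, compare \cite{KL02}. By induction on $n$, every nonnegative solution of $D_i = \sum_j a_j \zeta_{i+j} D_{i+j}$ satisfies
\begin{equation}
\label{E:homog}
  D_0 = \sum_{k=0}^n Z_k \sum_{j > n} a_{j-k} \zeta_j D_j.
\end{equation}
Apply this to $D_i = \sigma_{-i}^2 - \omega S_i$. For fixed $k$, the inner sum tends to zero as $n \to \infty$. By \eqref{E:regular}, there is $j_0$ such that for all $k \leq n$ it is at most $C \sigma_{-n}^2 + \sum_{j=1}^{j_0} X_{-n-j}^2$, a variable whose law does not depend on $n$. As $\sum_k Z_k < \infty$, the right-hand side of \eqref{E:homog} tends to zero in probability. Thus $D_0 = 0$, and likewise for every $D_i$.
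\end{proof}

\begin{corollary}
\label{C:square}
Let $\omega > 0$. Equations \eqref{E:ARCH} have a stationary solution for every innovation law allowed by Condition~\ref{C:basic} if and only if $\sum_j u_j^2 = \infty$.
\end{corollary}

\begin{proof}
If $\sum_j u_j^2 < \infty$, then $\kappa < 1$ when $\Var(\zeta)$ is small. If $\sum_j u_j^2 = \infty$, then $\kappa = \infty$, and we verify (iv) with the linear statistic of Harris and Keane \cite{HK97}. Let
\[
  \Lambda_n = \sum_{j=1}^n u_j \{ \1(\zeta_j > 1) - \Pr(\zeta > 1) \}, \qquad
  v_n = \sum_{j=1}^n u_j^2.
\]
By Definition~\ref{D:adjoint}, $\E[W_n \Lambda_n] = \E^*[\Lambda_n] = v_n \E[(\zeta - 1)_+]$. By Hoeffding's inequality, $v_n^{-1/2} \Lambda_n$ has bounded moments of all orders under $\Pr$. H\"older's inequality now gives $\E[W_n^r] \to \infty$ for every $r > 1$.
\end{proof}

The equations with and without intercept turn out to be complementary. For $\kappa < 1$, the solutions in (b) below are those of \cite{GSS18}.

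\begin{corollary}
\label{C:dichotomy}
If $\kappa \neq 1$, then exactly one of the following holds:
\begin{itemize}
\item[(a)] for $\omega > 0$ there is a stationary solution;
\item[(b)] for $\omega = 0$ there is a causal stationary solution with $0 < \E[X_0^2] < \infty$.
\end{itemize}
The solution in (b) is unique up to scale and has a finite moment of some order greater than two.
\end{corollary}

\begin{proof}
If (a) fails, then $W_n$ is bounded in $L^r$ for some $r > 1$, by Lemma~\ref{L:L2} or Theorem~\ref{T:exist}(iv). We may therefore pass to the limit in $L^1$ in $W_{0,n} = \bar a_n + \sum_{j \leq n} a_j \zeta_j W_{j,n}$. This shows that $\sigma_t^2 = \lim_n W_{-t,n}$ is a solution as in (b). Conversely, take a solution as in (b) and put $\mu = \E[\sigma_0^2]$. By \eqref{E:homog} and causality, $\E[\sigma_0^2 \mid \F_n] = \mu W_n$. Hence $\sigma_0^2 = \mu \lim_n W_n$, and Theorem~\ref{T:exist}(iii) fails.
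\end{proof}

\begin{theorem}
\label{T:threshold}
Fix the law of $\eps_0$ and let $\omega > 0$. There exists $d_c \in [0, 1/2)$ such that the FIGARCH$(0,d,0)$ equations, given by \eqref{E:FIGARCH} with $\phi = \beta = 1$, have a stationary solution if and only if $d > d_c$. Moreover, $d_c > 0$ if and only if $\E[|\eps_0|^{2r}] < \infty$ for some $r > 1$.
\end{theorem}

\begin{proof}
Here $u_n = u_n(d) = d(d+1) \cdots (d+n-1)/n!$, which is of order $n^{d-1}$. Let $I$ be the set of $d \in (0,1)$ for which a solution exists. By Corollary~\ref{C:square}, $I \supset [1/2, 1)$. The first claim follows from the first two steps below.

\smallskip
{\it Step 1: $I$ is increasing.}
Let $d_1 < d_2$ and $w_n = u_n(d_1)/u_n(d_2)$. The ratio $w_{n+1}/w_n = (d_1+n)/(d_2+n)$ increases to one. A bounded log-convex sequence with $w_0 = 1$ is the renewal sequence of a possibly terminating renewal set $\tau'$ (Kaluza's theorem; see \cite{Kingman72}). Renewal sequences multiply when independent renewal sets are intersected. So if $\tau$ has parameter $d_2$ and is independent of $\tau'$, then $\tau \cap \tau'$ is the renewal set with parameter $d_1$.

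Now $W_n$ is the average over $\tau$ of $\prod_{j \in \tau \cap [1,n]} \zeta_j$. Hence $W_n(d_1)$ is the average over $\tau'$ of $\E[W_n(d_2) \mid \zeta_j, j \in \tau']$, and $\E[W_n(d_1)^r] \leq \E[W_n(d_2)^r]$ for $r > 1$. As $\kappa$ increases with $d$, statement (iv) of Theorem~\ref{T:exist} passes from $d_1$ to $d_2$.

\smallskip
{\it Step 2: $I$ is open.}
Let $d \in I$ and $\delta = d/2$. By Proposition~\ref{P:positive}, $b_k(\theta) < 1$ for some $k$ and some $\theta \in [\theta_0, 1)$. Each term of the series defining $b_k(\theta)$ is continuous in $d$. By the inequalities of Jensen and H\"older, the terms with $n > N$ sum to at most $(km)^\theta (\sum_{n > N} n^{-2})^{1-\theta}$, and $m$ is bounded near $d$. So $b_k(\theta) < 1$ in a neighbourhood of $d$. There $\E^*[L_{0,k}] > 0$ by Jensen's inequality, and thus $\gamma > 0$.

\smallskip
{\it Step 3: positivity of $d_c$.}
If $\E[\zeta^r] = \infty$ for all $r > 1$, then (iv) holds for every $d$, since $W_1 \geq d \zeta_1$. Suppose instead that $\E[\zeta^r] < \infty$ for some $r \in (1,2]$. By \eqref{E:expansion} and Burkholder's inequality,
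\[
  \E[|\Delta_n|^r] \leq C \Bigl( u_n^r + \sum_{k=1}^{n-1} u_{n-k}^r \E[|\Delta_k|^r] \Bigr),
\]
with $C$ not depending on $d$. Since $u_n \leq e \, d \, n^{d-1}$ for $n \geq 1$, we have $\sum_{n \geq 1} u_n^r \to 0$ as $d \downarrow 0$. For small $d$, therefore, $\sum_n \E[|\Delta_n|^r] < \infty$. Then $W_n$ is bounded in $L^r$ and (iv) fails.
\end{proof}

% =====================================================================
\section{Marginal regular variation}
\label{S:tail}

This section and the next concern the minimal solution, under one more condition.

\begin{condition}
\label{C:tail}
We have $\gamma > 0$ and $\E[\zeta \log \zeta] < \infty$, and the support of $\zeta$ contains a half-line.
\end{condition}

Gaussian and Student innovations meet the two requirements on $\zeta$. The support enters only through Lemma~\ref{L:jump}.

We first write $S_0$ as a functional of a Markov chain. Let $\K$ be the convex cone of pairs $\xi = (s,z)$, where $s \geq 0$ and $z = (z(j))_{j \geq 1}$ is a nonnegative sequence with
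\[
  |z| := \sum_j z(j) \leq s, \qquad \sum_j j^\delta z(j) \leq ms.
\]
Put $\be = (1, (a_j)) \in \K$. Starting from $\xi_0 = \xi$, define $\xi_n = (s_n, z_n) \in \K$ by the linear recursion
\begin{equation}
\label{E:chain}
  \xi_n = \bigl( s_{n-1}, z_{n-1}(\,\cdot + 1) \bigr) + Z_n \be, \qquad Z_n = \zeta_n z_{n-1}(1).
\end{equation}
For $\xi = \be$, this $Z_n$ is the one defined before, and $s_n = Z_0 + \cdots + Z_n$ and $|z_n| = W_n$. In general, $|z_n| = |z_{n-1}| - z_{n-1}(1) + Z_n$. So $|z_n|$ is a martingale, and
\begin{equation}
\label{E:order}
  Z_n \leq |z_n| \leq s_n = s_{n-1} + Z_n, \qquad \sum_{k=1}^n z_{k-1}(1) \leq s_{n-1}.
\end{equation}
Furthermore, $s_n$ increases to
\[
  V(\xi) = s + \sum_{j \geq 1} z(j) \zeta_j S_j.
\]
In particular $V(\be) = S_0$. If $V(\xi)$ is finite, then $|z_n| = \sum_{j > n} z(j) + \sum_{k=1}^n Z_k \bar a_{n-k}$ tends to zero. Put $T(t) = \inf\{n \geq 0 : s_n > t\}$.

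\begin{lemma}
\label{L:weak}
For all $\xi \in \K$ and $x > 0$,
\[
  \Pr(V(\xi) - s > x) \leq C (s|z|)^{1/2}/x, \qquad \Pr(V(\xi) > x) \leq Cs/x.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first. By the Cauchy--Schwarz inequality, $\sum_j j^{\delta/2} z(j) \leq (ms|z|)^{1/2}$. Proposition~\ref{P:positive} and \eqref{E:Holder} thus give
\begin{equation}
\label{E:frac}
  \E[(V(\xi) - s)^{\theta_0}] \leq C (s|z|)^{\theta_0/2}.
\end{equation}
Start the chain at $\be$, and let $t \geq 1$, $0 < \eta < 1$ and $T = T(t)$. By the maximal inequality, $\Pr(\sup_n W_n > \eta t) \leq 1/(\eta t)$. On $\{T < \infty, W_T \leq \eta t\}$ we have $s_T \leq 2t$. By \eqref{E:frac}, the conditional probability of $S_0 > 4t$ is then at most $C \eta^{\theta_0/2}$. For a small fixed $\eta$, therefore,
\[
  \Pr(S_0 > 4t) \leq \frac{1}{\eta t} + \frac{1}{8} \Pr(S_0 > t).
\]
Iteration shows that $\Pr(S_0 > x) \leq C/x$ for all $x > 0$. By independence, $V_j = \zeta_j S_j$ obeys the same bound.

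We add these bounds in the manner of Stein and Weiss \cite{SW69}. By homogeneity, assume $|z| = 1$. Then
\begin{align*}
  \Pr \Bigl( \sum_j z(j) V_j > 2x \Bigr)
  &\leq \sum_j \Pr(V_j > j^2 x) + \frac{1}{x} \sum_j z(j) \, \E[(V_j \wedge j^2 x - x)_+] \\
  &\leq \frac{C}{x} \sum_j z(j) (1 + \log j) \leq \frac{C s^{1/2}}{x}. \qedhere
\end{align*}
\end{proof}

\begin{proposition}
\label{P:mean}
As $x \to \infty$, we have $\E[S_0; S_0 \leq x] \sim \gamma^{-1} \log x$.
\end{proposition}

\begin{proof}
The expectation equals $\sum_k q_k$, where $q_k = \sum_n \E[Z_n^{(k)}; S_0 \leq x] \leq 1$. By Lemma~\ref{L:gamma} and Kingman's subadditive ergodic theorem, $L_{0,k}/k \to \gamma < \infty$ almost surely under $\Pr^*$. Fix $\eta > 0$.

Since $S_0 \geq Z_n^{(k)}$, equation \eqref{E:adjoint} gives $q_k \leq \Pr^*(L_{0,k} \leq \log x) \leq x^{1-\theta} b_k(\theta)$ for $\theta < 1$. By Proposition~\ref{P:positive}, the terms with $k > C \log x$ have a bounded sum if $C$ is large. Those with $(1 + \eta) \gamma^{-1} \log x < k \leq C \log x$ tend to zero uniformly. This proves the upper bound.

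If $(\gamma + 2\eta) k \leq \log x$, then by \eqref{E:adjoint} and Lemma~\ref{L:weak},
\[
  1 - q_k \leq \Pr^*(L_{0,k} > (\gamma + \eta)k) + \Pr^*(\tau_k > k^{2/\delta})
  + k^{2/\delta} e^{(\gamma + \eta)k} \, C e^{-(\gamma + 2\eta)k}.
\]
The right-hand side does not depend on $x$ and vanishes as $k \to \infty$. This proves the lower bound.
\end{proof}

To pass from the truncated mean to the tail, we prove a renewal theorem under the adjoint law. The use of a harmonic function and a martingale for this purpose goes back to Kesten \cite{Kesten74}.

For $\xi \in \K$ with $z \neq 0$, let $\Pr_\xi^*$ be the law of $(\zeta_n)_{n \geq 1}$ under which $(\zeta_1, \ldots, \zeta_n)$ has density $|z_n|/|z|$ with respect to $\Pr$, for every $n$. This is a Doob transform, so $\xi_n$ remains a Markov chain. All times $T(t)$ are finite under $\Pr_\xi^*$, since $\E[|z_n|; s_n \leq t] \to 0$.

Fix a nondecreasing Lipschitz function $\varphi : [0,\infty) \to [0,1]$ that vanishes on $[0,1]$; constants may now depend on $\varphi$. Put
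\[
  F(\xi) = \E[\varphi(V(\xi))], \qquad R(\xi) = F(\xi)/|z|.
\]
By Lemma~\ref{L:weak}, $F(\xi) \leq Cs$. Let $t \leq 1$ and $T = T(t)$. On $\{T = \infty\}$ we have $\varphi(V(\xi)) = 0$, and on $\{T < \infty\}$ we have $z_T \neq 0$. The strong Markov property thus gives
\begin{equation}
\label{E:harmonic}
  R(\xi) = \E_\xi^*[R(\xi_{T(t)})], \qquad 0 < t \leq 1.
\end{equation}
For $K \geq 2$, call a state {\em $(K,t)$-good} if $s \leq Kt$ and $|z| \geq t/K$.

\begin{lemma}
\label{L:good}
There are numbers $\chi(K)$, tending to zero as $K \to \infty$, with the following property. Let $z \neq 0$ and $s \leq t$, put $T = T(t)$, and let $B$ be the event that $\xi_T$ is not $(K,t)$-good. Then $\Pr_\xi^*(B) \leq \chi(K) s/|z|$. If $t \leq 1/4$, then also $\E_\xi^*[R(\xi_T); B] \leq \chi(K) s/|z|$.
\end{lemma}

\begin{proof}
We have to bound the $\Pr$-expectations of $|z_T|$ and $F(\xi_T)$ on $B \cap \{T < \infty\}$ by $\chi(K)s$.

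If $|z_T| < t/K$, then $s_T \leq 2t$, and for $t \leq 1/4$ Lemma~\ref{L:weak} gives $F(\xi_T) \leq Ct K^{-1/2}$. Since $\Pr(T < \infty) \leq Cs/t$, this case contributes at most $Cs K^{-1/2}$.

If $s_T > Kt$, then $Z_T > (K-1)t$ and $s_T \leq 2 Z_T$. So both $|z_T|$ and $F(\xi_T)$ are at most $C Z_T$. Writing $y_n = z_{n-1}(1)$, we have
\[
  \E[Z_T; T < \infty, Z_T > (K-1)t]
  = \int v \, \E \Bigl[ \sum_{n \leq T} y_n \1 \bigl( y_n > (K-1)t/v \bigr) \Bigr] \Pr(\zeta \in \rmd v).
\]
By \eqref{E:order}, $\sum_{n \leq T} y_n \leq V(\xi) \wedge t$. Hence the inner expectation vanishes for $v \leq K-1$. For larger $v$ it is at most $\E[V(\xi) \wedge t; V(\xi) > t/v] \leq Cs(1 + \log v)$, by Lemma~\ref{L:weak}. This case therefore contributes at most $Cs \, \E[\zeta(1 + \log \zeta); \zeta > K-1]$.
\end{proof}

\begin{lemma}
\label{L:jump}
For $K \geq 2$ and $0 < \eta \leq 1/4$ there exist $A \geq 4$ and $\pi > 0$ such that, for every $t > 0$ and every $(K,t)$-good $\xi$, the time $T = T(At)$ satisfies
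\begin{equation}
\label{E:jump}
  s_{T-1} \leq \eta At, \qquad At < Z_T < (1 + \eta) At
\end{equation}
with $\Pr_\xi^*$-probability at least $\pi$. On this event, $|R(\xi_T) - R(At\be)| \leq C_2 \sqrt{\eta}$, where $C_2 > 0$ does not depend on $K$, $\eta$, $t$ or $\xi$.
\end{lemma}

\begin{proof}
For the first claim, assume $t = 1$ by homogeneity. Choose an integer $l$ with $mK l^{-\delta} \leq 1/(2K)$. Then $z(j) \geq 1/(2Kl)$ for some $j \leq l$. With probability at least $\Pr(\zeta \leq 1)^l > 0$, none of $\zeta_1, \ldots, \zeta_{j-1}$ exceeds one. In that case $s_{j-1} \leq Kl$ and $1/(2Kl) \leq z_{j-1}(1) \leq K$.

Choose $A \geq Kl/\eta$ such that $[A/K, \infty)$ lies in the support of $\zeta$. The function $y \mapsto \Pr(A < \zeta y < (1+\eta)A)$ is positive and lower semicontinuous on $[1/(2Kl), K]$, and hence bounded away from zero. So $T = j$ and \eqref{E:jump} hold with $\Pr$-probability at least some $\pi > 0$. On this event the density $|z_j|/|z|$ is at least one.

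For the second claim, \eqref{E:chain} and \eqref{E:jump} give $\xi_T = At\be + \xi'$, where $\xi' \in \K$ has first coordinate at most $2\eta At$. For such a state $\xi'$, by linearity of $V$ and Lemma~\ref{L:weak},
\[
  0 \leq F(At\be + \xi') - F(At\be)
  \leq \Pr(V(\xi') > \sqrt{\eta}) + C \sqrt{\eta} \, \Pr(V(At\be) > 1/2)
  \leq C \sqrt{\eta} \, At.
\]
It remains to note that $At \leq |z_T| \leq (1 + 2\eta)At$ and $F(At\be) \leq CAt$.
\end{proof}

\begin{theorem}
\label{T:tail}
Under Conditions~\ref{C:basic} and \ref{C:tail}, the minimal solution with $\omega > 0$ satisfies
\[
  \lim_{x \to \infty} x^2 \Pr(\sigma_0 > x)
  = \lim_{x \to \infty} x^2 \Pr(|X_0| > x) = \frac{\omega}{\gamma}.
\]
\end{theorem}

\begin{proof}
We first show that $R(\be/x) = x \E[\varphi(S_0/x)]$ converges as $x \to \infty$. Fix $K$ and $\eta$, take $A$ and $\pi$ from Lemma~\ref{L:jump}, and fix an integer $N \geq 1$. Put $t_k = A^{k-N-1}$ for $k = 0, \ldots, N$, so that $t_N \leq 1/4$. Start the chain at $\xi = \be/x$ with $x \geq 1/t_0$, and define
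\[
  R_k = R(\xi_{T(t_k)}), \qquad \rho_k = R(A t_k \be) \leq C.
\]
By \eqref{E:harmonic}, $R_0, \ldots, R_N$ is a nonnegative $\Pr_\xi^*$-martingale with mean $R(\be/x)$.

Let $G_k$ be the event that $\xi_{T(t_k)}$ is $(K,t_k)$-good and $|R_k - \rho_k| > 2 C_2 \sqrt{\eta}$. On $G_k$ we have $R_k \leq CK^2$. By Lemma~\ref{L:jump}, on $G_k$ the increment $D_k = R_{k+1} - R_k$ satisfies $|D_k| \geq C_2 \sqrt{\eta}$ with conditional probability at least $\pi$. Hence, for some $c(K,\eta) > 0$,
\[
  \E_\xi^*[e^{-R_{k+1}} - e^{-R_k}]
  = \E_\xi^*[e^{-R_k} (e^{-D_k} - 1 + D_k)] \geq c(K,\eta) \Pr_\xi^*(G_k).
\]
Summation gives $\sum_{k < N} \Pr_\xi^*(G_k) \leq 1/c(K,\eta)$. On the other hand, by Lemma~\ref{L:good},
\[
  |R(\be/x) - \rho_k| \leq \E_\xi^*[|R_k - \rho_k|]
  \leq 2 C_2 \sqrt{\eta} + C \chi(K) + CK^2 \Pr_\xi^*(G_k).
\]
Averaging over $k$, we arrive at
\[
  \Bigl| R(\be/x) - \frac{1}{N} \sum_{k=0}^{N-1} \rho_k \Bigr|
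  \leq 2 C_2 \sqrt{\eta} + C \chi(K) + \frac{CK^2}{c(K,\eta) N}, \qquad x \geq A^{N+1}.
\]
The average does not depend on $x$. The right-hand side can be made arbitrarily small by choosing first $\eta$ and $K$ and then $N$. So $R(\be/x)$ has a finite limit $c_\varphi$.

Take $\varphi(v) = \{(v-1)_+/h\} \wedge 1$ with $h > 0$. All limit points of $x \Pr(S_0 > x)$ then lie between $c_\varphi$ and $(1+h) c_\varphi$. As $h$ is arbitrary, $x \Pr(S_0 > x)$ converges, and by Proposition~\ref{P:mean} the limit is $1/\gamma$. This is the claim for $\sigma_0^2 = \omega S_0$. The claim for $X_0^2 = \eps_0^2 \sigma_0^2$ follows by conditioning on $\eps_0$, with Lemma~\ref{L:weak} providing the domination.
\end{proof}

% =====================================================================
\section{The back-and-forth tail chain}
\label{S:BFTC}

We now confirm that $\Pr^*$ describes the innovations around an extreme of the volatility. By \eqref{E:adjoint}, the ratio $W_{-t,n}/W_{0,n}$, $n \geq |t|$, is a nonnegative supermartingale under $\Pr^*$. So the limits
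\[
  M_t = \lim_{n \to \infty} W_{-t,n}/W_{0,n}, \qquad t \in \ZZ,
\]
exist $\Pr^*$-almost surely, and $\E^*[M_t] \leq 1$. Let $Y$ be independent of all else under $\Pr^*$, with $\Pr^*(Y > y) = 1/y$ for $y \geq 1$.

\begin{theorem}
\label{T:BFTC}
Under the conditions of Theorem~\ref{T:tail}, for every integer $h \geq 0$, as $x \to \infty$,
\begin{equation}
\label{E:BFTC}
  \law \Bigl( \sigma_0^2/x, \, (\sigma_t^2/\sigma_0^2, \eps_t)_{|t| \leq h} \Bigm| \sigma_0^2 > x \Bigr)
  \dto \law^* \bigl( Y, (M_t, \eps_t)_{|t| \leq h} \bigr),
\end{equation}
where $\law$ and $\law^*$ denote laws under $\Pr$ and $\Pr^*$.
\end{theorem}

\begin{proof}
We may assume $\omega = 1$.

\smallskip
{\it Step 1: dominant jumps.}
Let $\xi \in \K$ with $z \neq 0$, and let $K$, $\eta$ and $A$ be as in Lemma~\ref{L:jump}. By Lemma~\ref{L:good} and Fatou's lemma, with $\Pr_\xi^*$-probability at least $1 - \chi(K)s/|z|$ the state $\xi_{T(A^k)}$ is $(K,A^k)$-good for infinitely many $k$. On this event, \eqref{E:jump} occurs for infinitely many $t = A^k$, by the conditional Borel--Cantelli lemma. Letting $K \to \infty$ and then $\eta \downarrow 0$, we obtain
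\begin{equation}
\label{E:dominant}
  \liminf_{n \to \infty} s_{n-1}/|z_n| = 0 \qquad \mbox{$\Pr_\xi^*$-almost surely.}
\end{equation}

For each $|i| \leq h$, run the chain \eqref{E:chain} from $\be$ at time $i$. For $n \geq h$, let $\tilde\xi_n = (\tilde s_n, \tilde z_n)$ be the sum of these chains. It also follows \eqref{E:chain}, and $|\tilde z_n| = \sum_{|i| \leq h} W_{i,n} \geq W_n$. So, given $\F_h$, the law of $(\zeta_{h+n})_{n \geq 1}$ under $\Pr^*$ is bounded by a multiple of $\Pr^*_{\tilde\xi_h}$. Thus \eqref{E:dominant} holds for $\tilde\xi_n$ under $\Pr^*$. Now $|\tilde z_n|/W_n$ has a finite limit, and
\begin{equation}
\label{E:WZ}
  0 \leq W_{i,n} - Z_{i,n} \leq \tilde s_{n-1}, \qquad |i| \leq h < n.
\end{equation}
It follows that $\liminf_n \tilde s_{n-1}/Z_{0,n} = 0$. For $0 < \eta < 1$, the stopping time
\[
  T = \inf \{ n > h + 1/\eta : \tilde s_{n-1} \leq \eta Z_{0,n} \}
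\]
is therefore finite under $\Pr^*$. Put $\mu_t = Z_{-t,T}/Z_{0,T}$. By \eqref{E:WZ}, as $\eta \downarrow 0$, we have $\mu_t \to M_t$ and $Z_{0,T}/W_T \to 1$ almost surely under $\Pr^*$.

\smallskip
{\it Step 2: passage to the limit.}
On $\{T < \infty\}$, equation \eqref{E:chain} gives $\sigma_t^2 = Z_{-t,T} S_T + D_t$ for $|t| \leq h$, with $D_t \geq 0$. Under $\Pr$, the variable $S_T$ is a copy of $S_0$ independent of $\F_T$. Given $\F_T$, the sum $\sum_t D_t$ is distributed as $V(\xi')$ for some $\xi' \in \K$ with first coordinate $\tilde s_{T-1}$. By Lemma~\ref{L:weak}, it exceeds $\sqrt{\eta} \, x$ with conditional probability at most $C \sqrt{\eta} \, Z_{0,T}/x$. If it does not, and if $Z_{0,T} S_T > x$, then
\[
  0 \leq (\sigma_0^2 - Z_{0,T} S_T)/x \leq \sqrt{\eta}, \qquad
  |\sigma_t^2/\sigma_0^2 - \mu_t| \leq \sqrt{\eta} \, (1 + \mu_t).
\]

Let $f$ be a Lipschitz function with values in $[0,1]$, and let $f_x$ be its value at the vector on the left-hand side of \eqref{E:BFTC}. By Theorem~\ref{T:tail}, on $\{T < \infty\}$ the lower limit of $x \E[f_x \1(\sigma_0^2 > x) \mid \F_T]$ is at least
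\[
  Z_{0,T} \Bigl\{ \frac{1}{\gamma} \int_1^\infty f \bigl( y, (\mu_t, \eps_t)_{|t| \leq h} \bigr) \frac{\rmd y}{y^2}
  - C \Bigl( 1 \wedge \sqrt{\eta} \sum_{|t| \leq h} \mu_t \Bigr) \Bigr\},
\]
where $C$ depends on $f$ and $h$. Apply Fatou's lemma, change to $\Pr^*$ by means of the density $W_T$, and let $\eta \downarrow 0$. This gives
\[
  \liminf_{x \to \infty} \E[f_x \mid \sigma_0^2 > x]
  \geq \E^* \bigl[ f \bigl( Y, (M_t, \eps_t)_{|t| \leq h} \bigr) \bigr].
\]
The same inequality for $1 - f$ finishes the proof.
\end{proof}

For a stationary sequence, convergence of the conditional laws as in \eqref{E:BFTC} implies multivariate regular variation of all finite-dimensional distributions \cite[Theorem~2.1]{BS09}. So $\{\sigma_t^2\}$ is jointly regularly varying with index one and spectral tail process $\{M_t\}$.

% =====================================================================
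\section{Examples}
\label{S:examples}

The first example recovers the Markov case and the next two concern FIGARCH. The last one shows that Theorem~\ref{T:tail} needs some assumption on the support of $\zeta$. In all of them, $\omega > 0$.

\begin{example}
\label{Ex:IGARCH}
Let $a_j = a(1-a)^{j-1}$ with $0 < a < 1$, and let $\eps_0$ be standard normal. This is the IGARCH$(1,1)$ model $\sigma_t^2 = a\omega + (a \eps_{t-1}^2 + 1 - a) \sigma_{t-1}^2$. With $A_n = a \zeta_n + 1 - a$, we have $W_n = A_1 \cdots A_n$ and $M_{-n} = 1/(A_1 \cdots A_n)$. Under $\Pr^*$, the factors $1/A_n$ are independent with law \eqref{E:Segers} for $\alpha = 1$. So $\{M_t\}$ is the back-and-forth tail chain of \cite{Segers07}. Comparing Theorem~\ref{T:tail} with Goldie's constant \cite{Goldie91} gives $\gamma = \E[A_1 \log A_1]/a$.
\end{example}

\begin{example}
\label{Ex:FIGARCH}
In the FIGARCH$(p,d,q)$ model \eqref{E:FIGARCH}, we have $a_j \asymp j^{-1-d}$ and $u_j \asymp j^{d-1}$. So Theorem~\ref{T:exist} applies for every value of $\kappa$. If $d \geq 1/2$, then by Corollary~\ref{C:square} there is a unique stationary solution whenever $\eps_0^2$ is non-degenerate. If $d < 1/2$, then there is no stationary solution when
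\[
  \E[\eps_0^4] \leq 1 + \Bigl( \sum_{j \geq 1} u_j^2 \Bigr)^{-1}.
\]
For Gaussian or Student innovations, a stationary FIGARCH process has tail index two whenever it exists, whatever the value of $d$.
\end{example}

\begin{example}
\label{Ex:Gauss}
For FIGARCH$(0,d,0)$ with $d < 1/2$, Gauss's summation formula gives
\[
  \kappa = (\E[\eps_0^4] - 1) \Bigl( \frac{\Gamma(1-2d)}{\Gamma(1-d)^2} - 1 \Bigr).
\]
At $d = 0.34$, the ratio of gamma functions is $1.4979\ldots$, so that $\kappa < 1$ for standard normal innovations at this and at slightly larger values of $d$. By Theorem~\ref{T:threshold},
\[
  0.34 < d_c < 1/2.
\]
In particular, the Gaussian FIGARCH$(0,d,0)$ equations with positive intercept and $d \leq 0.34$ have no stationary solution, causal or otherwise.
\end{example}

\begin{example}
\label{Ex:lattice}
Let $a_1 = 1$ and let $\zeta$ take the values $0$ and $2$ with probability $1/2$ each. Then $\gamma = \log 2$ and $S_0 = 2^{N+1} - 1$, where $\Pr(N \geq k) = 2^{-k}$ for $k \geq 0$. Lemma~\ref{L:weak} and Proposition~\ref{P:mean} still apply. However, the limit points of $x \Pr(S_0 > x)$ fill the interval $[1,2]$, and $S_0$ is not regularly varying.
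\end{example}

% =====================================================================
\begin{thebibliography}{99}\footnotesize

\bibitem{BBM96} Baillie, R.T., Bollerslev, T. and Mikkelsen, H.O. (1996). Fractionally integrated generalized autoregressive conditional heteroskedasticity. {\it J. Econometrics} {\bf 74}, 3--30.

\bibitem{BDM02} Basrak, B., Davis, R.A. and Mikosch, T. (2002). Regular variation of GARCH processes. {\it Stochastic Process. Appl.} {\bf 99}, 95--115.

\bibitem{BS09} Basrak, B. and Segers, J. (2009). Regularly varying multivariate time series. {\it Stochastic Process. Appl.} {\bf 119}, 1055--1080.

\bibitem{BL18} Berger, Q. and Lacoin, H. (2018). Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift. {\it J. Inst. Math. Jussieu} {\bf 17}, 305--346.

\bibitem{Birkner04} Birkner, M. (2004). A condition for weak disorder for directed polymers in random environment. {\it Electron. Commun. Probab.} {\bf 9}, 22--25.

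\bibitem{BP92} Bougerol, P. and Picard, N. (1992). Stationarity of GARCH processes and of some nonnegative time series. {\it J. Econometrics} {\bf 52}, 115--127.

\bibitem{CH06} Carmona, P. and Hu, Y. (2006). Strong disorder implies strong localization for directed polymers in a random environment. {\it ALEA} {\bf 2}, 217--229.

\bibitem{CdH13} Cheliotis, D. and den Hollander, F. (2013). Variational characterization of the critical curve for pinning of random polymers. {\it Ann. Probab.} {\bf 41}, 1767--1805.

\bibitem{DGLT09} Derrida, B., Giacomin, G., Lacoin, H. and Toninelli, F.L. (2009). Fractional moment bounds and disorder relevance for pinning models. {\it Comm. Math. Phys.} {\bf 287}, 867--887.

\bibitem{DG96} Ding, Z. and Granger, C.W.J. (1996). Modeling volatility persistence of speculative returns: a new approach. {\it J. Econometrics} {\bf 73}, 185--215.

\bibitem{DRS08} Douc, R., Roueff, F. and Soulier, P. (2008). On the existence of some ARCH($\infty$) processes. {\it Stochastic Process. Appl.} {\bf 118}, 755--761.

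\bibitem{GLT10} Giacomin, G., Lacoin, H. and Toninelli, F.L. (2010). Marginal relevance of disorder for pinning models. {\it Comm. Pure Appl. Math.} {\bf 63}, 233--265.

\bibitem{GT06} Giacomin, G. and Toninelli, F.L. (2006). Smoothing effect of quenched disorder on polymer depinning transitions. {\it Comm. Math. Phys.} {\bf 266}, 1--16.

\bibitem{GSS18} Giraitis, L., Surgailis, D. and \v{S}karnulis, A. (2018). Stationary integrated ARCH($\infty$) and AR($\infty$) processes with finite variance. {\it Econometric Theory} {\bf 34}, 1159--1179.

\bibitem{Goldie91} Goldie, C.M. (1991). Implicit renewal theory and tails of solutions of random equations. {\it Ann. Appl. Probab.} {\bf 1}, 126--166.

\bibitem{HK97} Harris, M. and Keane, M. (1997). Random coin tossing. {\it Probab. Theory Related Fields} {\bf 109}, 27--37.

\bibitem{JL24} Junk, S. and Lacoin, H. (2024). Strong disorder and very strong disorder are equivalent for directed polymers. Preprint.

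\bibitem{JLtail} Junk, S. and Lacoin, H. (2024). The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

\bibitem{JL25} Junk, S. and Lacoin, H. (2025). Coincidence of critical points for directed polymers for general environments and random walks. Preprint.

\bibitem{KL02} Kazakevi\v{c}ius, V. and Leipus, R. (2002). On stationarity in the ARCH($\infty$) model. {\it Econometric Theory} {\bf 18}, 1--16.

\bibitem{KL03} Kazakevi\v{c}ius, V. and Leipus, R. (2003). A new theorem on the existence of invariant distributions with applications to ARCH processes. {\it J. Appl. Probab.} {\bf 40}, 147--162.

\bibitem{Kesten73} Kesten, H. (1973). Random difference equations and renewal theory for products of random matrices. {\it Acta Math.} {\bf 131}, 207--248.

\bibitem{Kesten74} Kesten, H. (1974). Renewal theory for functionals of a Markov chain with general state space. {\it Ann. Probab.} {\bf 2}, 355--386.

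\bibitem{Kingman72} Kingman, J.F.C. (1972). {\it Regenerative Phenomena.} Wiley, London.

\bibitem{Lacoin10} Lacoin, H. (2010). The martingale approach to disorder irrelevance for pinning models. {\it Electron. Commun. Probab.} {\bf 15}, 418--427.

\bibitem{Mourrat12} Mourrat, J.-C. (2012). On the delocalized phase of the random pinning model. In {\it S\'eminaire de Probabilit\'es XLIV}, 401--407. Springer, Heidelberg.

\bibitem{Nelson90} Nelson, D.B. (1990). Stationarity and persistence in the GARCH(1,1) model. {\it Econometric Theory} {\bf 6}, 318--334.

\bibitem{Segers07} Segers, J. (2007). Multivariate regular variation of heavy-tailed Markov chains. arXiv:math/0701411.

\bibitem{SW69} Stein, E.M. and Weiss, N.J. (1969). On the convergence of Poisson integrals. {\it Trans. Amer. Math. Soc.} {\bf 140}, 35--54.

\bibitem{Yoshida10} Yoshida, N. (2010). Localization for linear stochastic evolutions. {\it J. Stat. Phys.} {\bf 138}, 598--618.

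\end{thebibliography}

\end{document}
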